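\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem*{remark}{Remark}

\newcommand{\e}{\mathrm{e}}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}

\title{Exponential sums over primes almost always have square root size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
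We determine the order of magnitude of the prime exponential sum at almost every frequency. For each $\eta>0$ there is a $c>0$ such that, for all large $x$,
$$c\sqrt{x\log x}\le \Bigg|\sum_{n\le x}\Lambda(n)\e(\alpha n)\Bigg|\le c^{-1}\sqrt{x\log x}$$
for all $\alpha\in[0,1]$ outside a set of measure $\eta$. An analogous result holds for every set of primes of positive relative density. We also show that, for almost all $\alpha$, the exponent $1/6$ in a lower bound of Bazin can be replaced by the optimal exponent $1/2$. The proofs use the recently established zero-free half-plane for Dirichlet $L$-functions.
\end{abstract}

\section{Introduction}
\subsection{Main results}

How small can the exponential sums
$$\psi(x;\alpha):=\sum_{n\le x}\Lambda(n)\e(\alpha n),\qquad \pi(x;\alpha):=\sum_{p\le x}\e(\alpha p)$$
be, where $\e(\theta):=\exp(2\pi i\theta)$? Aymone and Ramar\'e asked whether they are always unbounded, and Bazin \cite{bazin} proved that their partial sums reach $x^{1/6-\eps}$ for every $\alpha$. One expects much more: square root cancellation should be the truth, so that $\psi(x;\alpha)$ should normally be as large as its $L^2$ norm, which is $\sim\sqrt{x\log x}$.

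We prove that this is so, up to constants, for almost all $\alpha$ (Theorem \ref{main}). The proof goes through a lower bound in short intervals of any length $y=o(x)$ (Theorem \ref{short}), and it applies to every dense set of primes (Theorem \ref{general}). Our results are metric: we do not improve the exponent $1/6$ for an individual $\alpha$. We describe the results for $\Lambda$ first, and then their general form.

\subsection{The case of primes}

Upper bounds for $\psi(x;\alpha)$ go back to Vinogradov. His minor arc exponent $4/5$ was recently lowered to $19/24$ by Maynard, Pandey and Radziwi\l\l{} \cite{mpr}, and then to $63/80$ in \cite{cubic}. To describe the lower bounds, we define for an arithmetic function $f$ and an integer $y\ge1$
$$V_f(x,y;\alpha):=\frac1x\sum_{-y<n\le x}\Bigg|\sum_{\substack{n<m\le n+y\\ 1\le m\le x}}f(m)\e(\alpha m)\Bigg|^2.$$

\begin{theorem}[Bazin \cite{bazin}]\label{bazin}
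Fix $\eps>0$. Uniformly in $\alpha$, we have $V_\Lambda(x,y;\alpha)\gg y\log x$ for $y\le x^{1/3-\eps}$, and hence $\sup_{n\le x}|\psi(n;\alpha)|\gg x^{1/6-\eps}$.
\end{theorem}

On average over $\alpha$, Vaughan \cite{vaughan} proved $\int_0^1|\psi(x;\alpha)|\de\alpha\gg\sqrt x$ and suggested that the true order is $\sqrt{x\log x}$. Goldston \cite{goldston} improved the constant in the trivial upper bound, and a second proof of Vaughan's bound is given in \cite{ejlt}. Vaughan's bound is compatible with $\psi(x;\alpha)$ being tiny outside a set of measure $o(1)$. Even an $L^1$ bound of the expected order would only give information on \emph{some} set of positive measure. Our main result describes almost every $\alpha$.

\begin{theorem}\label{main}
For every $\eta>0$ there is a $c>0$ such that, for all sufficiently large $x$,
$$c\sqrt{x\log x}\le|\psi(x;\alpha)|\le c^{-1}\sqrt{x\log x}$$
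for all $\alpha\in[0,1]$ outside a set of measure at most $\eta$.
\end{theorem}

The content of the theorem is the lower bound. It says that no limiting distribution of $\psi(x;\alpha)/\sqrt{x\log x}$ has an atom at $0$. We deduce it from the next result, which extends Theorem \ref{bazin} to all $y=o(x)$ at the cost of an exceptional set.

\begin{theorem}\label{short}
There is an absolute constant $c_0>0$ such that, for $1\le y\le x/2$, we have
$$V_\Lambda(x,y;\alpha)\gg y\log x$$
for all $\alpha\in[0,1]$ outside a set of measure $\ll(\log(x/y))^{-c_0}$. The implied constants are absolute.
\end{theorem}

\begin{corollary}\label{ae}
For almost all $\alpha$ we have
$$\limsup_{x\to\infty}\frac{|\psi(x;\alpha)|}{\sqrt{x\log x}}>0$$
and, for every $\eps>0$ and all $x\ge x_0(\alpha,\eps)$,
$$\sup_{n\le x}|\psi(n;\alpha)|\ge x^{1/2-\eps}.$$
\end{corollary}

The exponent $1/2$ cannot be improved. Indeed the Carleson--Hunt inequality gives $\psi(x;\alpha)\ll x^{1/2+\eps}$ for almost all $\alpha$, as noted in \cite{bazin} following a remark of Gabdullin.

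\begin{corollary}\label{norms}
Fix $0<s\le2$ and $\eta>0$. For all large $x$, uniformly over measurable sets $E\subset[0,1]$ of measure at least $\eta$,
$$\int_E|\psi(x;\alpha)|^s\de\alpha\asymp(x\log x)^{s/2}.$$
\end{corollary}

\begin{remark}
The case $s=1$, $E=[0,1]$ is the order of magnitude suggested by Vaughan. He also suggested an asymptotic formula, which we do not prove.
\end{remark}

\subsection{The case of dense sets of primes}

Theorems \ref{main} and \ref{short} are the case $f=\Lambda$ of the following statement, in which no equidistribution of $f$ is assumed.

\begin{theorem}\label{general}
Fix $\rho>0$. Let $0\le f\le\Lambda$ satisfy $\sum_{n\le x}f(n)\ge\rho x$, and put $F(\alpha):=\sum_{n\le x}f(n)\e(\alpha n)$.
\begin{enumerate}
\item[(i)] For $1\le y\le x/2$, we have $V_f(x,y;\alpha)\gg_\rho y\log x$ outside a set of measure $\ll_\rho(\log(x/y))^{-c_0}$.
\item[(ii)] For every $\eta>0$ there is a $c=c(\rho,\eta)>0$ such that, if $x\ge x_0(\rho,\eta)$, then $c\le|F(\alpha)|/\sqrt{x\log x}\le c^{-1}$ outside a set of measure at most $\eta$.
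\end{enumerate}
\end{theorem}

\begin{corollary}\label{dense}
Fix $\rho,\eta>0$. If $x$ is large and $\mathcal A$ is a set of at least $\rho\pi(x)$ primes up to $x$, then
$$\Bigg|\sum_{p\in\mathcal A}\e(\alpha p)\Bigg|\asymp_{\rho,\eta}|\mathcal A|^{1/2}$$
outside a set of measure at most $\eta$. In particular this applies to $\pi(x;\alpha)$.
\end{corollary}

No such statement holds for dense sets of integers, as the example of an interval shows.

\subsection{Notation}

Norms, convolutions and the inner product $\langle G,H\rangle=\int_0^1G\overline H$ are taken on $\R/\Z$, and $\widehat G(n):=\int_0^1G(\theta)\e(-n\theta)\de\theta$. We write $\varphi$ for Euler's function, $\tau$ for the divisor function and $c_q(n)$ for Ramanujan's sum. The Fej\'er kernel is $\Phi_y(\theta):=y^{-1}|\sum_{1\le h\le y}\e(h\theta)|^2$. For a finitely supported $f:\Z\to\R$ we use the unnormalised Gowers norm
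$$\|f\|_{U^3}^8:=\sum_{n\in\Z}\sum_{h\in\Z^3}\prod_{\omega\in\{0,1\}^3}f(n+\omega\cdot h).$$

We fix a smooth even function $W\ge0$, supported on $[-1,1]$, whose Fourier transform $w(u):=\int_\R W(v)\e(-uv)\de v$ is non-negative on $\R$ and at least $1$ on $[-2,2]$. A large multiple of the convolution square of a narrow even bump will do. Throughout, $x$ is large, and $\delta\in(0,1/12)$ is a small absolute constant chosen in Lemma \ref{fractions}. We put
$$P:=x^{1/1000},\qquad \cP:=\{p:P<p\le P^2\},\qquad Q_1:=x^{1/2+\delta},\qquad Q_2:=x^{1/2+2\delta},$$
and
$$\beta(q):=\mu(q)\,\#\{p\in\cP:p\mid q\}.$$
Note that $|\beta(q)|\le1000$ for $q\le x$.

\subsection{Outline of the proofs}

Theorem \ref{bazin} detects the size of $\psi$ through the major arcs near $\alpha$ with denominators up to $x^{1/3}$. We use denominators slightly larger than $x^{1/2}$, for which the arcs of width $1/x$ overlap heavily. For a reduced fraction $\xi=a/q$, put $\gamma(\xi):=\beta(q)/q$ if $Q_1<q\le Q_2$, and $\gamma(\xi):=0$ otherwise. Our test function is the real $1$-periodic function
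\begin{equation}\label{defT}
T(\theta):=x\sum_{\xi\in\Q}\gamma(\xi)W\big(x(\theta-\xi)\big).
\end{equation}
Its Fourier coefficients are
$$\widehat T(n)=w(n/x)\,g(n),\qquad g(n):=\sum_{Q_1<q\le Q_2}\frac{\beta(q)}qc_q(n).$$
If $Q_2<p\le x$ is prime, then $c_q(p)=\mu(q)$ for all these $q$. Therefore
\begin{equation}\label{onprimes}
\widehat T(p)\ge\sum_{p'\in\cP}\frac1{p'}\sum_{\substack{Q_1/p'<m\le Q_2/p'\\ p'\nmid m}}\frac{\mu^2(m)}m\gg\log x.
\end{equation}
Testing $\psi$ against a Farey dissection is Vaughan's idea \cite{vaughan}, and the use of the identity $c_q(p)=\mu(q)$ in this context appears in \cite{ejlt}.

By \eqref{onprimes}, $\psi$ correlates with $T$ on the whole circle. Our main inequality shows that this correlation is evenly spread, down to arcs whose length is a large multiple of $1/x$.

\begin{theorem}\label{key}
Let $c_0=1/1280$. Let $S$ be a trigonometric polynomial whose frequencies are primes in $(x^{2/3},x]$. Let $2\le K\le x$, and let $\phi$ be a trigonometric polynomial with frequencies in $[-x/K,x/K]$ and with $\widehat\phi(0)=0$. Then
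$$|\langle S,T\phi\rangle|\ll\|S\|_2\,\|\phi\|_\infty\,(x\log x)^{1/2}(\log K)^{-c_0}.$$
\end{theorem}

A direct approach would require square root cancellation for primes in progressions to moduli beyond $x^{1/2}$. We use an upper bound sieve instead. The coefficients of $T$ are concentrated on integers with few small prime factors, and multiplying by $\phi$ shifts them. After a shift most of their mass lies on composite numbers, where $S$ has no frequencies. Arguments based on this kind of disjointness of spectra were used for $L^1$ norms in \cite{br,ejlt}.

There are two difficulties. First, different shifts of $\widehat T$ must be nearly orthogonal. This is a fourth moment estimate for $T$, which we prove in Section \ref{arcs} from a power saving in the $U^3$ norm of $\beta$. Second, a shift divisible by many small primes is invisible to a sieve with those primes. In Section \ref{sifting} we turn this divisibility into extra averaging, which allows us to sieve with larger primes.

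Finally, Theorem \ref{key} shows that $\psi$ is large somewhere in almost every arc of length $O(1/x)$. On such an arc it behaves like a bounded holomorphic function, so it is large nearly everywhere in the arc. This is done in Section \ref{proofs}.

The only deep arithmetic input is the following combination of two results.

\begin{theorem}[OpenAI \cite{qrh}; Baker and Harman \cite{bh}]\label{mobius}
No Dirichlet $L$-function vanishes in the half-plane $\operatorname{Re}s>7/8$. Consequently, uniformly in $\theta$,
$$\sum_{n\le N}\mu(n)\e(n\theta)\ll N^{19/20}.$$
\end{theorem}

The first assertion is the main theorem of the preprint \cite{qrh}. Baker and Harman showed that a zero-free half-plane $\operatorname{Re}s>a$, with $3/5\le a<1$, gives the exponent $(1+a)/2+\eps$ in the second. Any fixed zero-free half-plane would suffice for us, after reducing $P$.

\section{Major arcs beyond $x^{1/2}$}\label{arcs}

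\subsection{Uniformity of the weights}

The M\"obius function is quadratically uniform \cite{gtmob}, but the quasipolynomial savings in the literature (see for example \cite{teravainen}) are too weak for our purpose. The short prime factor built into $\beta$ lets us save a power. We start as in Gowers's work \cite{gowers}, and then play sums of primes against their reciprocals, in the spirit of sum-product arguments such as \cite{bkt}.

\begin{lemma}\label{uniform}
There is an absolute constant $\kappa>0$, independent of $\delta$, such that $\|\beta\Ind_{[1,X]}\|_{U^3}\ll X^{1/2}x^{-\kappa}$ for $x^{1/2}\le X\le x$.
\end{lemma}

\begin{proof}
We have $\beta(n)=-\sum_{p\in\cP,\,p\mid n}\mu(n/p)$ unless $p^2\mid n$ for some $p\in\cP$. On $[1,X]$ the difference is bounded and supported on $O(X/P)$ integers, so its norm is $\ll X^{1/2}P^{-1/8}$. By the triangle inequality it suffices to save a power of $x$ for the bounded function
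$$f(n):=\Ind_{[1,X]}(n)\sum_{\substack{p\in\cP,\ Y<p\le2Y\\ p\mid n}}\mu(n/p),\qquad P\le Y\le P^2.$$
Suppose that $\|f\|_{U^3}\ge\eps X^{1/2}$ with $0<\eps\le1/2$. In this proof, $A\gtrsim B$ and $B\lesssim A$ mean $A\gg\eps^CB$ for some absolute $C$.

Embed $[1,X]$ in $\Z/X'\Z$ for a prime $X'\in[10X,20X]$. Gowers's argument, together with the Balog--Szemer\'edi--Gowers and Pl\"unnecke theorems, gives the following (see \cite[Proposition 5.4]{gtu3}). There are a set $H$ of $\gtrsim X$ integers in $(-X,X)$ and frequencies $\theta_h\in\frac1{X'}\Z/\Z$ such that
\begin{equation}\label{deriv}
\Big|\sum_nf(n)f(n+h)\e(\theta_hn)\Big|\gtrsim X\qquad(h\in H),
\end{equation}
and the graph $\Gamma:=\{(h\bmod X',\theta_h):h\in H\}$ satisfies $|5\Gamma-4\Gamma|\lesssim X$. Put $\mathcal Z:=\{\zeta:(0,\zeta)\in4\Gamma-4\Gamma\}$. Since $\Gamma$ is a graph, the sums in $\Gamma+(\{0\}\times\mathcal Z)$ are distinct, and so $|\mathcal Z|\lesssim1$.

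We sum \eqref{deriv} over $h$ with suitable unimodular weights $b_h$, and open $f(n)$ by writing $n=pm$. The sum belonging to each $p$ is $O(X^2/Y)$, so it is $\gtrsim X^2/Y$ for $\gtrsim Y$ primes $p$. By pigeonholing the length $X/p$ into short intervals, we find a single $N\asymp X/Y$ such that
$$\Big|\sum_{m\le N}\mu(m)\sum_{h\in H}b_hf(pm+h)\e(\theta_hpm)\Big|\gtrsim NX$$
for $\gtrsim Y$ primes $p$. Put
$$B_u(\theta):=\sum_{1\le m,\,m+u\le N}\mu(m)\mu(m+u)\e(m\theta).$$
The Cauchy--Schwarz inequality in the variable $pm+h$ gives, for each of these primes,
$$\sum_{|u|<N}\ \sum_{\substack{h,h'\in H\\ h-h'=pu}}\big|B_u\big(p(\theta_h-\theta_{h'})\big)\big|\gtrsim N^2X.$$
Hence there are $\gtrsim N$ values of $u$ with the following property: for $\gtrsim Y$ primes $p\in(Y,2Y]$ there is a $\zeta_p$ with
\begin{equation}\label{zeta}
(pu,\zeta_p)\in\Gamma-\Gamma\qquad\text{and}\qquad|B_u(p\zeta_p)|\gtrsim N.
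\end{equation}

Fix such a $u$. By the large sieve, the set where $|B_u|\gtrsim N$ is covered by $\lesssim1$ arcs of length $2/N$. So we may keep $\gtrsim Y$ of the primes and assume that all the points $p\zeta_p$ lie within $2/N$ of one of them, say $\psi_u$. These primes have $\gtrsim Y^3$ solutions to $p_1+p_2=p_3+p_4$, of which $O(Y^2)$ have $\{p_1,p_2\}=\{p_3,p_4\}$. Either $Y\lesssim1$, and we are done, or there is another solution. For that solution, \eqref{zeta} shows that $\zeta:=\zeta_{p_1}+\zeta_{p_2}-\zeta_{p_3}-\zeta_{p_4}$ lies in $\mathcal Z$. Multiplying by $p_1p_2p_3p_4$, we obtain
$$p_1p_2p_3p_4\,\zeta\equiv R\psi_u+O(Y^3/N)\pmod1,\qquad R:=(p_1+p_2)(p_3p_4-p_1p_2).$$
Here $0<|R|\ll Y^3$. There are $O(Y^3)$ choices for the primes and $\lesssim1$ choices for $\zeta$. Thus $\psi_u$ is within $O(Y^3/N)$ of a set of $\lesssim Y^6$ points that does not depend on $u$.

Since $B_u'\ll N^2$, we may move each $\psi_u$ to a grid of spacing $\gtrsim1/N$ and keep $|B_u(\psi_u)|\gtrsim N$. This leaves $\lesssim Y^9$ possible points, so one point $\theta$ serves for $\gtrsim NY^{-9}$ values of $u$. With $M(\vartheta):=\sum_{m\le N}\mu(m)\e(m\vartheta)$, Parseval's identity and Theorem \ref{mobius} give
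$$N^3Y^{-9}\lesssim\sum_u|B_u(\theta)|^2=\int_0^1|M(\theta-\vartheta)M(\vartheta)|^2\de\vartheta\ll N^{29/10}.$$
As $Y^9\le x^{0.018}$ and $N^{1/10}\gg x^{0.049}$, this forces $\eps$ to be at most a negative power of $x$.
\end{proof}

\subsection{Correlations of the test function}

Let $k\in\{2,4\}$, let $r_1,\dots,r_k$ be rational, and let $v_1,\dots,v_k$ be real. By \eqref{defT},
\begin{equation}\label{expand}
\int_0^1\prod_{i=1}^kT(\theta+r_i+v_i)\de\theta=x^k\sum_{(\xi_i)}\prod_{i=1}^k\gamma(\xi_i+r_i)\int_\R\prod_{i=1}^kW\big(x(\theta+v_i-\xi_i)\big)\de\theta,
\end{equation}
where $(\xi_i)$ runs over $\Q^k$ modulo simultaneous translation by an integer. The equalities among the $\xi_i$ define a partition of $\{1,\dots,k\}$.

\begin{lemma}\label{fractions}
The following holds if $\delta$ is small enough. Suppose that the $r_i$ have a common denominator $d\le x^\delta$ and that $|v_i|\le x^{\delta-1}$. Then every partition with a block of size one contributes $O(x^{k/2-\delta})$ to \eqref{expand}.
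\end{lemma}

\begin{proof}
We may assume that $\{1\}$ is a block and, after shifting $\theta$, that $r_1=0$. Write $\xi_i+r_i=a_i/q_i$ in lowest terms, and $(a,s):=(a_1,q_1)$. Choose $u,t$ with $at-us=1$ and $0\le t<s$. The coprime pairs $(s,t)$ with $0\le t<s$ parametrise $\xi_1$ modulo $1$. For $i\ge2$ define integers $m_i,n_i$ by
\begin{equation}\label{basis}
d\,(a_i-r_iq_i,\ q_i)=m_i(a,s)+n_i(u,t).
\end{equation}
Then
$$q_i=\frac{m_is+n_it}d,\qquad \xi_1-\xi_i=\frac{n_i}{dsq_i}.$$
In a non-zero term we have $\xi_1-\xi_i\ll x^{\delta-1}$, so $m_i,n_i\ll x^{6\delta}$. The partition depends only on the vectors $(m_i,n_i)$, and every $n_i$ is non-zero. We fix these vectors, at the cost of a factor $x^{O(\delta)}$.

Conversely, \eqref{basis} defines $a_i$ and $q_i$ in terms of $(s,t)$, and we must require them to be coprime integers. A common divisor of $a_i$ and $q_i$ divides $n_i$. So the requirement depends only on the matrix $\left(\begin{smallmatrix}a&u\\ s&t\end{smallmatrix}\right)$ modulo $\mathfrak m:=d^2|n_2\cdots n_k|$. It is unchanged when the second row is added to the first, so it depends only on $(s,t)$ modulo $\mathfrak m$. We fix this residue class, at the cost of another factor $x^{O(\delta)}$.

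Put $\beta_0:=\beta\Ind_{(Q_1,Q_2]}$. We are left with
$$x^{k-1}\sum_{\substack{0\le t<s,\ (s,t)=1\\ (s,t)\text{ in a class mod }\mathfrak m}}\Xi(s,t)\prod_{i=1}^k\beta_0(q_i),\qquad \Xi(s,t):=\frac1{q_1\cdots q_k}\int_\R\prod_{i=1}^kW\Big(z+xv_i+\frac{xn_i}{dsq_i}\Big)\de z,$$
where $n_1:=0$. In the region where all $q_i\ge Q_1/2$, we have $\Xi\ll x^{-k/2}$ and $\nabla\Xi\ll x^{-k/2-1/2+O(\delta)}$.

Let $\Delta:=x^{-\kappa/4}$, and cut $[0,Q_2]^2$ into squares of side $\Delta x^{1/2}$. We discard the squares meeting the line $t=s$, and replace $\Xi$ by a constant on each remaining square that contributes. We then detect the condition $(s,t)=1$ by M\"obius inversion, and discard common divisors larger than $1/\Delta$. Each of these steps costs $O(\Delta x^{k/2+O(\delta)})$. There remain $O(\Delta^{-3}x^{O(\delta)})$ sums, each with a coefficient $O(x^{k/2-1})$, of the form
\begin{equation}\label{box}
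\sum_{s\in I}\sum_{t\in I'}\beta_0(s)\prod_{i=2}^kg_i(m_is+n_it),
\end{equation}
where $I,I'\subset[0,2Q_2]$ are arithmetic progressions and the $g_i$ are bounded.

To estimate \eqref{box}, embed it in $(\Z/X'\Z)^2$ for a sufficiently large prime $X'=x^{1/2+O(\delta)}$. Expand $\Ind_I$ and $\Ind_{I'}$ in Fourier series, whose $\ell^1$ norms are $O(\log x)$. Since $n_2\ne0$, each resulting phase is a linear phase in $s$ times a function of $m_2s+n_2t$, and linear phases do not change the $U^3$ norm. There are at most three forms $m_is+n_it$, and none is proportional to $s$. The generalised von Neumann inequality (three applications of Cauchy--Schwarz) and Lemma \ref{uniform} therefore bound \eqref{box} by
$$\ll(\log x)^2X'^{\,3/2}\|\beta_0\|_{U^3}\ll x^{1-\kappa+O(\delta)}.$$
In total we obtain $O(x^{k/2-\kappa/4+O(\delta)})$, which suffices when $\delta$ is small in terms of $\kappa$.
\end{proof}

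We now study the products $C_r(\theta):=T(\theta)T(\theta+r)$.

\begin{prop}\label{corr}
Let $d,D\le x^{\delta/8}$ be squarefree, let $r\in\frac1d\Z$, and let $2\le K\le x^{\delta/8}$. Then
\begin{equation}\label{mean}
\widehat{C_r}(0)=\sum_n\widehat T(n)^2\e(nr)=x\Big(\int_\R W^2\Big)\sum_{\xi\in\Q/\Z}\gamma(\xi)\gamma(\xi+r)+O(x^{1-\delta})
\end{equation}
and
\begin{equation}\label{var}
\sum_{\substack{0<|j|\le2x/K\\ D\mid j}}|\widehat{C_r}(j)|^2\ll\frac{\tau(dD)^2}{KD}(x\log x)^2.
\end{equation}
In particular $\|T\|_2^2\ll x\log x$.
\end{prop}

\begin{proof}
Formula \eqref{mean} is Lemma \ref{fractions} with $k=2$. For \eqref{var}, write $C_r=C^=+C^{\ne}$, where
$$C^=(\theta):=x^2\sum_{\xi\in\Q}\gamma(\xi)\gamma(\xi+r)W\big(x(\theta-\xi)\big)^2.$$

We first treat $C^=$. Let $\xi$ have squarefree denominator $q=eq'$, with $e=(q,d)$, and write $\xi=a_1/e+a_2/q'$. Then $\gamma(\xi+r)$ does not depend on $a_2$, and it is $O(d/q)$. The sum of $\e(-j\xi)$ over $a_2$ is $c_{q'}(j)$, of size at most $(q,j)$. So for $j\ne0$,
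$$\widehat{C^=}(j)\ll xd^2\sum_{q>Q_1}\frac{(q,j)}{q^2}\ll\frac{xd^2\tau(|j|)}{Q_1}.$$
Thus $C^=$ contributes $O(x^{2-\delta})$ to \eqref{var}, which is acceptable.

The contribution of $C^{\ne}$ is at most
$$\sum_{D\mid j}w(jK/x)|\widehat{C^{\ne}}(j)|^2=\frac1D\sum_{b\bmod D}\int_\R\frac xKW\Big(\frac{xv}K\Big)\int_0^1C^{\ne}(\theta)\,C^{\ne}\Big(\theta+\frac bD+v\Big)\de\theta\de v.$$
The inner integral is the part of \eqref{expand} with $\xi_1\ne\xi_2$ and $\xi_3\ne\xi_4$, where $(r_i)=(0,r,b/D,b/D+r)$ and $(v_i)=(0,0,v,v)$. By Lemma \ref{fractions}, all partitions other than $\{1,3\},\{2,4\}$ and $\{1,4\},\{2,3\}$ contribute $O(x^{2-\delta})$.

We bound these two partitions absolutely. The double integral over $\theta$ and $v$ of the five factors involving $W$, with the weight $x/K$, is $\ll(xK)^{-1}$. It vanishes unless $|\xi_1-\xi_2|\le2/x$. Fractions with denominators at most $2Q$ are $(2Q)^{-2}$-separated, and $Q_1^2\ge x$. Hence every interval $J$ of length $4/x$ satisfies
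$$\sum_{\xi\in J}\gamma(\xi)^2\ll\frac{\log x}x.$$
We apply this and the Cauchy--Schwarz inequality to the sum over $\xi_2$. With $D':=[d,D]$, the two partitions then contribute
$$\ll\frac{x^2\log x}{KD}\sum_{r'\in\frac1{D'}\Z/\Z}\ \sum_{\xi\in\Q/\Z}|\gamma(\xi)\gamma(\xi+r')|.$$
The double sum equals $\sum_{\mathcal C}(\sum_{\xi\in\mathcal C}|\gamma(\xi)|)^2$, where $\mathcal C$ runs over the cosets of $\frac1{D'}\Z/\Z$. A coset that meets the support of $\gamma$ has a unique representative $a_0/q_0$ with $(q_0,D')=1$, and $q_0\le Q_2$. It contains $\varphi(e)$ fractions of denominator $q_0e$ for each $e\mid D'$. So the inner sum is $\ll\tau(D')/q_0$, and the double sum is $\ll\tau(D')^2\log x$. This proves \eqref{var}.
\end{proof}

\section{Sifting the test function}\label{sifting}

\subsection{One range of primes}

Let $Z$ be at least a large absolute constant and at most $(\log x)^{1/20}$. Let $\cQ$ be the set of primes in $(\exp Z,\exp Z^{5/4}]$, and put
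$$\cL:=\sum_{p\in\cQ}\frac1p=\frac14\log Z+O(1/Z),\qquad \cL(h):=\sum_{p\in\cQ,\ p\nmid h}\frac1p.$$
We use Brun's pure sieve. Let $m:=\lceil10\cL\rceil$, let $\cD$ be the set of products of at most $2m$ distinct primes from $\cQ$, and let
$$\nu(n):=\sum_{d\in\cD,\ d\mid n}\mu(d).$$
Then $\nu\ge0$, and $\nu(n)=1$ if no prime of $\cQ$ divides $n$. Every $d\in\cD$ is at most $R:=\exp(Z^{13/10})=x^{o(1)}$.

\begin{lemma}\label{diag}
For every integer $h$, we have $\sum_n\widehat T(n)^2\nu(n+h)\ll x\log x\,\exp(-\cL(h))$.
\end{lemma}

\begin{proof}
For $d\in\cD$, let $\cM(d,h)$ be the mean value of the periodic function $n\mapsto g(n)^2\Ind_{d\mid n+h}$. Put $\cM:=\cM(1,0)$, so that $\cM\ll\log x$. The sum over $\xi$ in \eqref{mean} is the mean value of $g(n)^2\e(nr)$. Detecting $d\mid n+h$ with additive characters, we get
$$\sum_{d\mid n+h}\widehat T(n)^2=x\Big(\int_\R W^2\Big)\cM(d,h)+O(x^{1-\delta}).$$

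In the definition of $g$, write $q=q_0e$ with $e\mid d$ and $(q_0,d)=1$. The primes of $\cQ$ are smaller than $P$, so $\beta(q_0e)=\mu(e)\beta(q_0)$. The orthogonality of Ramanujan sums gives
$$\cM(d,h)=\frac1d\sum_{(q_0,d)=1}\frac{\beta(q_0)^2\varphi(q_0)}{q_0^2}\Bigg(\sum_{\substack{e\mid d\\ Q_1<q_0e\le Q_2}}\frac{\mu(e)c_e(h)}e\Bigg)^2.$$
The inner sum is always at most $\tau(d)$ in size. It is complete when $Q_1<q_0\le Q_2/d$, and empty when $q_0\le Q_1/d$ or $q_0>Q_2$. Hence, for some $A_d$ independent of $h$,
$$\cM(d,h)=\frac{A_d}d\prod_{p\mid d}\Big(1-\frac{c_p(h)}p\Big)^2+O\Big(\frac{\tau(d)^2\log 2d}d\Big).$$
Summing over $h\bmod d$ gives $\cM=A_d\prod_{p\mid d}(1+p^{-1}-p^{-2})+O(\tau(d)^2\log2d)$. Eliminating $A_d$, we find
$$\cM(d,h)=\cM\prod_{p\mid d}u_p+O\Big(\frac{\tau(d)^3\log2d}d\Big),\qquad u_p:=\frac{(1-c_p(h)/p)^2}{p+1-1/p}.$$
Here $0\le u_p\le2/p$, and $u_p\ge1/p$ if $p\nmid h$.

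The error terms sum over $d\in\cD$ to $\ll\exp(8\cL)\log R\ll Z^4$, which is $\ll\exp(-\cL)\log x$. For the main terms, the Bonferroni inequalities give
$$\sum_{d\in\cD}\mu(d)\prod_{p\mid d}u_p\le\prod_{p\in\cQ}(1-u_p)+\frac{(2\cL)^{2m+1}}{(2m+1)!}\le\exp(-\cL(h))+\exp(-20\cL).$$
The remaining error $O(Rx^{1-\delta})$ is negligible.
\end{proof}

\begin{lemma}\label{onerange}
Let $S$ be as in Theorem \ref{key}, let $2\le K\le x^{\delta/8}$, and let $\phi$ have its frequencies in $[-x/K,x/K]$. Suppose that there are $J$ squarefree integers in $[D,x^{\delta/8}]$ such that every difference of two frequencies of $\phi$ is a multiple of one of them. Then
$$|\langle S,T\phi\rangle|^2\ll\|S\|_2^2\,x\log x\Bigg(\sum_h|\widehat\phi(h)|^2\exp(-\cL(h))+\frac{\|\phi\|_\infty^2R^2J^{1/2}}{K^{1/2}D^{1/4}}\Bigg).$$
\end{lemma}

\begin{proof}
We have $\nu\ge0$, and $\nu=1$ at the frequencies of $S$. By the Cauchy--Schwarz inequality, $|\langle S,T\phi\rangle|^2$ is at most $\|S\|_2^2$ times
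$$\sum_n\nu(n)|\widehat{T\phi}(n)|^2=\sum_{d\in\cD}\frac{\mu(d)}d\sum_{r\in\frac1d\Z/\Z}\int_0^1C_r(\theta)\,\Psi_r(\theta)\de\theta,\qquad \Psi_r(\theta):=\phi(\theta+r)\overline{\phi(\theta)}.$$
The integral equals $\sum_j\widehat{C_r}(-j)\widehat{\Psi_r}(j)$. Since $\widehat{\Psi_r}(0)=\sum_h|\widehat\phi(h)|^2\e(hr)$, the terms with $j=0$ add up to
$$\sum_h|\widehat\phi(h)|^2\sum_n\widehat T(n)^2\nu(n+h),$$
and Lemma \ref{diag} applies.

The other $j$ that occur are differences of frequencies of $\phi$, and $\|\Psi_r\|_2\le\|\phi\|_\infty^2$. We apply the Cauchy--Schwarz inequality, and then \eqref{var} with each of the $J$ given moduli $D_1$. Using $\tau(D_1)^2/D_1\ll D^{-1/2}$, we find that these $j$ contribute
$$\ll\|\phi\|_\infty^2\,x\log x\,\frac{J^{1/2}}{K^{1/2}D^{1/4}}\sum_{d\le R}\tau(d).$$
The last sum is at most $R^2$.
\end{proof}

\subsection{Choosing the range}

Lemma \ref{onerange} gives nothing for frequencies $h$ that are divisible by most primes of $\cQ$. However, the difference of two such frequencies has a large divisor, and this pays for a sieve in the next range.

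\begin{proof}[Proof of Theorem \ref{key}]
We may assume that $\|\phi\|_\infty\le1$ and, after decreasing $K$, that $K\le x^{\delta/8}$. We may also assume that $K$ is large, since otherwise the Cauchy--Schwarz inequality suffices. Put
$$Z_1:=(\log K)^{1/20},\qquad Z_{i+1}:=Z_i^{5/4},$$
and let $I$ be the least index with $Z_I\ge\log\log x$. Then $Z_i\le(\log x)^{1/20}$ for $i\le I$. We write $\cQ_i,\cL_i,\cL_i(h),R_i$ for the objects of the previous subsection with $Z=Z_i$.

Call $h$ \emph{$i$-rich} if $\cL_i(h)<\cL_i/8$. If $0<|h|\le x$, then the primes of $\cQ_I$ that divide $h$ have reciprocal sum at most $\exp(-Z_I)\log x\le1$. So no frequency of $\phi$ is $I$-rich.

For $i<I$ we test richness on a small sample. Choose $n_i:=\lceil Z_i\rceil$ primes from $\cQ_i$ independently, taking $p$ with probability $1/(p\cL_i)$. Let $\cH_i$ be the set of integers divisible by at least $3n_i/4$ of them. By Chebyshev's inequality, a given $i$-rich integer lies outside $\cH_i$ with probability $O(1/Z_i)$. Since $\sum_h|\widehat\phi(h)|^2\le1$, Markov's inequality shows that
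\begin{equation}\label{sample}
\sum_{h\ i\text{-rich},\ h\notin\cH_i}|\widehat\phi(h)|^2\le Z_i^{-1/2}
\end{equation}
fails with probability $O(Z_i^{-1/2})$. Two of the chosen primes coincide with probability at most $n_i^2\exp(-Z_i)$. As $Z_1$ is large, we can fix a choice in which, for every $i<I$, the primes are distinct and \eqref{sample} holds.

Put $\cH_I:=\emptyset$. For $1\le i\le I$, let $\phi_i$ be the part of $\phi$ with frequencies in $(\cH_1\cap\dots\cap\cH_{i-1})\setminus\cH_i$, where the empty intersection is $\Z$. Then $\phi=\sum_i\phi_i$. The Fourier multiplier $\Ind_{p\mid h}$ is an average of translations, so it has norm $1$ on $L^\infty$. Summing over the possible sets of chosen primes that divide $h$, we see that the multipliers $\Ind_{\cH_i}$ and $1-\Ind_{\cH_i}$ have norm at most $3^{n_i}$. Thus
$$\|\phi_i\|_\infty\le\exp(O(Z_i)).$$

We apply Lemma \ref{onerange} to $\phi_i$ with $Z=Z_i$. By \eqref{sample}, and because no frequency is $I$-rich, its first term is
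$$\sum_h|\widehat{\phi_i}(h)|^2\exp(-\cL_i(h))\le\exp(-\cL_i/8)+Z_i^{-1/2}\ll Z_i^{-1/32}.$$
For $i=1$ we take $J=D=1$. The second term is then at most $\exp(O(Z_1^{13/10})-Z_1^{20}/2)$.

For $i\ge2$, any two frequencies of $\phi_i$ lie in $\cH_{i-1}$. Their difference is therefore divisible by a product of $\lceil n_{i-1}/2\rceil$ of the primes chosen from $\cQ_{i-1}$. There are $J\le2^{n_{i-1}}$ such products. They are squarefree, of size $x^{o(1)}$, and at least
$$D:=\exp(Z_{i-1}^2/2)=\exp(Z_i^{8/5}/2).$$
So the second term is at most $\exp(O(Z_i^{13/10})-Z_i^{8/5}/8)$.

In all cases we obtain $|\langle S,T\phi_i\rangle|\ll\|S\|_2(x\log x)^{1/2}Z_i^{-1/64}$. The theorem follows, since $\sum_iZ_i^{-1/64}\ll Z_1^{-1/64}=(\log K)^{-1/1280}$.
\end{proof}

\section{Proofs of the main results}\label{proofs}

\subsection{Short intervals}

\begin{proof}[Proof of Theorem \ref{general}(i)]
We may assume that $x$ is large in terms of $\rho$, as otherwise the bound for the exceptional set is trivial. Put $K:=x/y$. Let $S$ be the part of $F$ coming from the primes in $(x^{2/3},x]$. Then
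$$\|S\|_2^2\ll x\log x,\qquad \|F-S\|_2^2\ll x^{2/3}(\log x)^2,$$
and \eqref{onprimes} gives $\langle S,T\rangle\gg\rho x\log x$.

Let $\chi$ be any measurable function with $|\chi|\le1$. We apply Theorem \ref{key} to $\phi=\Phi_y*\chi-\widehat\chi(0)$, and bound the contribution of $F-S$ by the Cauchy--Schwarz inequality. This gives
$$\big|\big\langle\Phi_y*(FT)-\langle S,T\rangle,\ \chi\big\rangle\big|\ll x\log x\,(\log K)^{-c_0}.$$
Hence the same bound holds for $\|\Phi_y*(FT)-\langle S,T\rangle\|_1$. By Markov's inequality,
\begin{equation}\label{local1}
|\Phi_y*(FT)(\alpha)|\gg\rho x\log x
\end{equation}
outside a set of measure $\ll\rho^{-1}(\log K)^{-c_0}$.

Next, \eqref{var} with $r=0$ and $d=D=1$ gives
$$\big\|\Phi_y*T^2-\|T\|_2^2\big\|_2^2\ll\frac{(x\log x)^2}{\min(K,x^{\delta/8})}.$$
So, outside a set of measure $\ll(\log K)^{-c_0}$,
\begin{equation}\label{local2}
\Phi_y*T^2(\alpha)\ll x\log x.
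\end{equation}
Where both \eqref{local1} and \eqref{local2} hold, the Cauchy--Schwarz inequality yields
\begin{equation}\label{local3}
\Phi_y*|F|^2(\alpha)\ge\frac{|\Phi_y*(FT)(\alpha)|^2}{\Phi_y*T^2(\alpha)}\gg\rho^2x\log x.
\end{equation}
This proves the result, because $V_f(x,y;\alpha)=\frac yx\,\Phi_y*|F|^2(\alpha)$ by Parseval's identity.
\end{proof}

\subsection{Pointwise values}

The last step is a compactness form of the Remez inequality.

\begin{proof}[Proof of Theorem \ref{general}(ii)]
Put $G:=F/\sqrt{x\log x}$. This is an entire function, and $\|G\|_2\le2$ for large $x$. The upper bound follows from Chebyshev's inequality. We prove the lower bound outside a set of measure $4\eta$, which is enough after rescaling $\eta$. All constants below may depend on $\rho$ and $\eta$, but not on $x$ or $f$.

Take $y=\lfloor x/K\rfloor$ with $K$ a large constant. By \eqref{local3}, there is a $b>0$ such that $\Phi_y*|G|^2\ge2b^2$ outside a set of measure $\eta$. For $A\ge1$, the mass of $\Phi_y$ on $A/x<|v|\le1/2$ is $O(K/A)$. If $A$ is a large enough constant, this part of the kernel contributes at most $b^2$ to $\Phi_y*|G|^2$ outside another set of measure $\eta$. Writing $G_\alpha(z):=G(\alpha+z/x)$, we deduce that, outside a set of measure $2\eta$,
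\begin{equation}\label{big}
\max_{-A\le z\le A}|G_\alpha(z)|\ge b.
\end{equation}

The frequencies of $G$ lie in $[1,x]$, so $\|G^{(k)}\|_2\le2(2\pi x)^k$. By Taylor's formula, the function $\alpha\mapsto\sup_{|z|\le2A}|G_\alpha(z)|$ has $L^2$ norm at most $2\exp(4\pi A)$. So there is a constant $B$ such that, outside a further set of measure $\eta$,
\begin{equation}\label{bounded}
\sup_{|z|\le2A}|G_\alpha(z)|\le B.
\end{equation}

Let $\mathcal F$ be the family of holomorphic functions on the disc $|z|<2A$ that are bounded by $B$ and satisfy \eqref{big}. We claim that there is a $c>0$ such that every $H\in\mathcal F$ satisfies
$$\operatorname{meas}\{z\in[0,1]:|H(z)|\le c\}\le\eta.$$
If not, choose $H_n\in\mathcal F$ violating this with $c=1/n$. By Montel's theorem a subsequence converges locally uniformly to some $H\in\mathcal F$. Then $|H|\le\eps$ on a subset of $[0,1]$ of measure at least $\eta$, for every $\eps>0$. So $H$ vanishes on a set of positive measure, and hence identically. This contradicts \eqref{big}.

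By \eqref{big} and \eqref{bounded}, $G_\alpha\in\mathcal F$ outside a set of measure $3\eta$. Therefore
$$\operatorname{meas}\{\alpha:|G(\alpha)|\le c\}=\int_0^1\operatorname{meas}\{z\in[0,1]:|G_\alpha(z)|\le c\}\de\alpha\le4\eta.\qedhere$$
\end{proof}

Taking $f=\Lambda$ proves Theorems \ref{main} and \ref{short}.

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{ae}]
Suppose that $\psi(x;\alpha)/\sqrt{x\log x}\to0$ on a set of positive measure. By Egorov's theorem the convergence is uniform on a set of positive measure, which contradicts Theorem \ref{main}.

For the second statement, fix $\eps\in(0,1/2)$ and put $x_j:=\exp((1+\eps)^j)$ and $y_j:=\lfloor x_j^{1-\eps}\rfloor$. The exceptional sets in Theorem \ref{short} for the pairs $(x_j,y_j)$ have measure $\ll_\eps(1+\eps)^{-c_0j}$. By the Borel--Cantelli lemma, almost every $\alpha$ lies in only finitely many of them. Each inner sum in $V_\Lambda$ is a difference of two partial sums, so for such an $\alpha$ and all large $j$,
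$$\sup_{n\le x_j}|\psi(n;\alpha)|\gg(y_j\log x_j)^{1/2}.$$
If $x_j\le x<x_{j+1}$ and $j$ is large, this gives $\sup_{n\le x}|\psi(n;\alpha)|\ge x^{(1-\eps)/(2+2\eps)}\ge x^{1/2-\eps}$. Finally, let $\eps$ tend to $0$ along a sequence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{norms}]
The upper bound follows from H\"older's inequality and Parseval's identity. For the lower bound, apply Theorem \ref{main} with $\eta/2$ in place of $\eta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dense}]
Let $f(p):=\frac12\log x$ for $p\in\mathcal A$ with $p>\sqrt x$, and let $f:=0$ elsewhere. Then $0\le f\le\Lambda$, and $\sum_nf(n)\ge\rho x/3$ for large $x$. The primes up to $\sqrt x$ contribute $O(\sqrt x/\log x)=o(|\mathcal A|^{1/2})$ to the exponential sum over $\mathcal A$. The result now follows from Theorem \ref{general}(ii).
\end{proof}

\end{document}
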